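\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\gl{{\rm GL}}
\def\Hom{{\rm Hom}}
\def\RHom{{\rm RHom}_\nabla}
\def\Tr{{\rm Tr}}
\def\tr{{\rm tr}}
\def\Div{{\rm Div}}
\def\Spec{{\rm Spec}\,}
\def\Spf{{\rm Spf}\,}
\def\red{{\rm red}}
\def\Fl{{\rm Fl}}
\def\A{{\bf A}}
\def\D{{\bf D}}
\def\F{{\bf F}}
\def\G{{\bf G}}
\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\CO{\mathcal{O}}
\def\CC{\mathcal{C}}
\def\CF{\mathcal{F}}
\def\CG{\mathcal{G}}
\def\CM{\mathcal{M}}
\def\CR{\mathcal{R}}
\def\CW{\mathcal{W}}
\def\CX{\mathcal{X}}

\begin{document}

\title{Families of Wach modules and congruences between crystalline deformation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

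\begin{abstract}
Let $p$ be odd and $K$ finite and unramified over $\Q_p$. We prove a trace formula for the crystalline deformation rings of an arbitrary $n$-dimensional mod $p$ representation of $G_K$: as the Hodge-Tate weights vary, traces on these rings satisfy every congruence satisfied by the characters of the algebraic representations of $\gl_n(\CO_K)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjecture of Buzzard, Diamond and Jarvis \cite{BDJ} describes the weights of a mod $p$ Galois representation through crystalline lifts of its local restrictions. The crystalline condition is imposed in characteristic zero, one weight at a time, so its definition offers no relation between different weights. Chang and Diamond \cite{CD} found such relations for reducible two-dimensional representations and small weights, by reducing Wach modules modulo $p$. In general, the conjectural $p$-adic Langlands correspondence predicts that crystalline representations of different weights are congruent to each other in the same way as the algebraic representations of $\gl_n(\CO_K)$. The Breuil-M\'ezard conjecture \cite{BM, EG} is the part of this prediction visible on cycles in characteristic $p$.

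Here we prove a form of the prediction modulo all powers of $p$. Let $p>2$, let $K/\Q_p$ be unramified of degree $f$ with residue field $k$, and let $F/\Q_p$ be a finite extension containing $K$, with integers $\CO$, uniformizer $\varpi$ and residue field $\F$. Write $S$ for the set of embeddings $K\to F$. Fix any continuous $\bar\rho:G_K\to\gl_n(\F)$, with universal framed deformation ring $R$. For a Hodge type $\mu=(\mu_{\tau,1}\ge\cdots\ge\mu_{\tau,n})_{\tau\in S}$, let $R^\mu$ be the crystalline quotient of $R$ of type $\mu$. We call $\mu$ \emph{regular} if all the inequalities are strict. By a theorem of Emerton and Gee there is a homomorphism
$$\Lambda=\CO[[y_1,\ldots,y_r]]\to R,\qquad r=n^2+fn(n-1)/2,$$
making every regular $R^\mu$ finite and torsion-free over $\Lambda$; we fix any one as in \S\ref{sec:def}. We then have trace maps $\Tr_\mu:R\to R^\mu\to\Lambda$. They are the local counterparts of traces of Hecke operators on forms of weight $\mu$. On the other side, let
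$$\chi_\mu=\prod_{\tau\in S}\frac{\det(z_{\tau,i}^{\mu_{\tau,j}})}{\det(z_{\tau,i}^{n-j})}$$
be the Weyl character. Taking the $z_{\tau,i}$ to be the eigenvalues of $\tau(g)$, we view it as a function of $g\in\gl_n(\CO_K)$, or on the space $\mathfrak c=\CO_K^{n-1}\times\CO_K^\times$ of characteristic polynomials. Our main result is a local analogue of the Eichler-Selberg trace formula:

\begin{thm}\label{thm:main}
For each $h\in R$ there is a unique $\Lambda$-valued measure $m_h$ on $\mathfrak c$ such that
$$\Tr_\mu(h)=\int_{\mathfrak c}\chi_\mu\,dm_h\quad\mbox{for all regular $\mu$.}$$
Equivalently, if a finite sum $\sum a_\mu\chi_\mu$ with $a_\mu\in F$ is $\CO$-valued on $\gl_n(\CO_K)$, then $\sum a_\mu\Tr_\mu$ is $\Lambda$-valued on $R$.
\end{thm}

There is no genericity hypothesis on $\bar\rho$, no bound on the weights, and no condition relating $p$ and $n$.

The theorem implies that the rings $R^\mu$ depend $p$-adically on $\mu$. Extend $\mu\mapsto\Tr_\mu$ to $(\Z^n)^S$ so that it is alternating in each $\mu_\tau$, and let $e$ be the exponent of the group $\gl_n(k)$.

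\begin{thm}\label{thm:cong}
\begin{enumerate}
\item If $\mu\equiv\mu'\bmod ep^m$, then $\Tr_\mu\equiv\Tr_{\mu'}\bmod p^{m+1}$.
\item For each regular $\mu$ there is a $c\ge0$ with the following property. If $m\ge c$ and $\mu'$ is a regular type congruent to $\mu$ modulo $ep^m$ up to reordering, then $R\to R^\mu/p^{m+1-c}$ factors through $R^{\mu'}$. If $R^\mu/\varpi$ is reduced, then we can take $c=0$.
\end{enumerate}
\end{thm}

Part (2) is a local substitute for multiplication by powers of the Hasse invariant.

We remark that for $\gl_2(\Q_p)$ such statements can be deduced from patching and the $p$-adic Langlands correspondence \cite{Kis09, Pas}. For $p\nmid 2n$, the patched modules of \cite{CEG} give a formula of the same shape, but with the trace taken only over the automorphic components of $R^\mu$. The comparisons of weights in higher rank that we know of concern cycles in characteristic $p$, under genericity hypotheses \cite{LLHLM, FLH} or for small weights \cite{Bar, BLL}. For arbitrary weights there is the necessary condition of Bhatt, Gee and Kisin \cite{BGK} for $R^\mu$ to be non-zero. Our proof is local and uses no automorphic forms. The measure $m_h$ should be the character of the $R[[\gl_n(\CO_K)]]$-module whose existence is conjectured in \cite{EGH}. We do not construct that module, and we treat neither ramified $K$ nor $p=2$.

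As in \cite{CD}, we work with lattices in $(\varphi,\Gamma)$-modules on which $\Gamma$ acts trivially modulo $\pi$. The new point is to let the Frobenius degenerate at all $p$-power roots of unity, and not only at those of order $p$. A degeneration at order $p^{l+1}$ has $p^l$ times the length of one at order $p$, but the same effect on the Hodge-Tate weights. Many different weights therefore appear in a single proper family. The congruences between them come from those between $\Gamma$-invariant divisors on the disc, and these turn out to be governed by Witt vectors.

In \S2 we fix notation and recall the results we use. In \S3 we treat torsion modules of rank one and relate them to Witt vectors. In \S4 we study the moduli of torsion modules in general. In \S5 we prove an integrality criterion for traces. In \S6 we construct the proper families of lattices, and in \S7 we compute their generic fibres and prove the theorems.

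\section{Generalities on Wach modules and deformations}

\subsection{Rings}
Let $\Gamma={\rm Gal}(K(\mu_{p^\infty})/K)$, with torsion subgroup $\Delta$, and let $\gamma\in\Gamma$ have cyclotomic character $\kappa=1+p$. The cyclotomic character has Hodge-Tate weight $1$; this is opposite to the convention of \cite{CD}.

The ring $\Z_p[[\pi]]$, with its usual $\varphi$ and $\Gamma$, has a Lubin-Tate coordinate $z$ with $\varphi(z)=pz+z^p$. Its $\Delta$-invariants are $A=\Z_p[[v]]$, where $v=z^{p-1}$. Setting $E=v+p$, we have
$$\varphi(v)=vE^{p-1},\qquad\gamma(v)=v(1+uE)\quad\mbox{with $u\in A^\times$.}$$
The polynomial $E_l=\varphi^l(E)$ has degree $p^l$. Its roots are the images of the points where $1+\pi$ has order $p^{l+1}$, and $\gamma$ permutes them transitively. Since $t=\log(1+\pi)$ is a uniformizer at these points, $\gamma^{p^l}$ acts on $E_l^jA/E_l^{j+1}A$ by $\kappa^{jp^l}$.

We always take $\Delta$-invariants. Thus \'etale $(\varphi,\Gamma)$-modules with coefficients in a ring $C$ killed by a power of $p$ are modules over $\CO_K\otimes C((v))$, and Wach modules \cite{Ber04} are modules over $\CO_K\otimes\CO[[v]]$. Such a module $M$ is a product of components $M_\tau$ for $\tau\in S$, and $(\varphi^*M)_\tau=\varphi^*(M_{\tau\varphi})$.

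\subsection{$\nabla$-modules}
Put $\partial=v^{-1}(\gamma-1)$, so $\partial v=uE$. A \emph{$\nabla$-module} over $C$ is a $C[[v]]$-module with a $C$-linear operator satisfying
$$\nabla(am)=\gamma(a)\nabla m+\partial(a)m,$$
that is, a module over the corresponding Ore extension (compare \cite{GLQ}). Then $\gamma=1+v\nabla$ is semilinear. If there is no $v$-torsion, giving $\nabla$ is the same as giving a semilinear $\gamma$ which is trivial modulo $v$. The derived homomorphisms are
$$\RHom(M,M')={\rm fib}\big({\rm RHom}(M,M')\to{\rm RHom}(\gamma^*M,M')\big).$$

The operator $\nabla$ is linear on modules killed by $E$. Put $b_i=(1-\kappa^i)/p$. If $\nabla$ acts on such a module $G$ as $b_i$, then it acts on $G(1)=G\otimes EA/E^2A$ as $b_{i+1}$. On $\varphi^*M$ we have $\nabla(1\otimes m)=E^{p-1}\otimes\nabla m$, so $\nabla$ is zero on $\varphi^*M/E$.

\subsection{Deformation rings}\label{sec:def}
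We use the following results.
\begin{enumerate}
\item[(a)] $R$ is a complete intersection, flat over $\CO$ of relative dimension $n^2(f+1)$ \cite{BIP}.
\item[(b)] $R^\mu$ is reduced and $\CO$-flat. A map from $R$ to a finite $F$-algebra factors through $R^\mu$ exactly when the resulting representation is crystalline of type $\mu$. If non-zero, $R^\mu$ is equidimensional, of relative dimension $r$ if $\mu$ is regular and less than $r$ otherwise \cite{Kis08}.
\item[(c)] The reduced Emerton-Gee stack defines a reduced quotient $R_\red$ of $R/\varpi$, equidimensional of dimension $r$, and each $R^\mu/\varpi$ is supported on $\Spec R_\red$ \cite[Thms.~4.8.12, 6.5.1]{EG}.
\item[(d)] For each $j$ there is a nilpotent thickening of $\Spec R_\red$ in $\Spec R/\varpi$ which contains every Artinian point whose $(\varphi,\Gamma)$-module has a projective $\varphi$-stable lattice of $v$-height at most $j$ with $\gamma\equiv1\bmod v$ \cite[\S\S3.3, 3.4]{EG}.
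\end{enumerate}
Let $y_1,\ldots,y_r\in R$ lift any system of parameters of $R_\red$. By (b) and (c), each $R^\mu$ is finite over $\Lambda$. It is torsion-free if $\mu$ is regular, and torsion otherwise. We define $\Tr_\mu$ over the fraction field of $\Lambda$; it takes values in $\Lambda$ because $\Lambda$ is normal.

\subsection{Derived schemes}
Our moduli spaces can have excess dimension, so we regard them as derived schemes. A morphism is \emph{quasi-smooth} if its tangent complex is perfect of amplitude at most $1$, and its \emph{virtual dimension} is the rank of that complex. We need three standard facts.
\begin{enumerate}
\item[(i)] A nilcomplete, infinitesimally cohesive \'etale sheaf with a cotangent complex, whose classical truncation is a scheme, is a derived scheme \cite[App.~C]{TV}.
\item[(ii)] Grothendieck's existence and algebraization theorems hold for projective derived formal schemes \cite[Ch.~8]{Lur}.
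\item[(iii)] Grothendieck duality holds \cite[Ch.~6]{Lur}. For a quasi-smooth closed immersion $i$ of codimension $s$ with normal bundle $\mathcal N$, one has $i^!=i^*\otimes\det\mathcal N[-s]$, compatibly with base change.
\end{enumerate}

Let $\CX$ be the derived stack of projective rank $n$ modules over $\CO_K\otimes C((v))$ with commuting \'etale actions of $\varphi$ and $\gamma$.

\begin{lem}\label{lem:smooth}
The map $\Spf R\to\CX$ is formally smooth of relative dimension $n^2$ in the derived sense.
\end{lem}
\begin{proof}
The tangent complex of $\CX$ is the shifted Herr complex of the adjoint module, which is perfect and compatible with base change \cite[\S5.1]{EG}. Let $h^i=\dim H^i(G_K,{\rm ad}\,\bar\rho)$. A derived hull at $\bar\rho$ is cut out by $h^2$ equations in $h^1$ variables over $\CO$. Its truncation is the usual versal ring, which by (a) has relative dimension $fn^2+h^0=h^1-h^2$. So the equations form a regular sequence, and the hull is classical. The ring $R$ is formally smooth over it.
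\end{proof}

\section{Rank one modules}

\subsection{Invariant divisors}
Let $D=v^d+s_1v^{d-1}+\cdots+s_d$ be the universal distinguished polynomial. Define closed subschemes
$$\Div_d\subset\Div_d'\subset\Spec\Z_p[[s_1,\ldots,s_d]]$$
by the conditions $D\mid\partial D$ and $D\mid\gamma D$ respectively.

\begin{lem}\label{lem:div}
The scheme $\Div'_d$ is finite over $\Z_p$. The scheme $\Div_d$ is finite flat with \'etale generic fibre, whose points are the polynomials $\prod_lE_l^{j_l}$ with $\sum_lj_lp^l=d$.
\end{lem}
\begin{proof}
The roots of an invariant $D$ are periodic points of $\gamma$. In characteristic $p$ they are topologically nilpotent zeros of a non-zero series $\gamma^j(v)-v\in\F_p[[v]]$, so they vanish. Hence $\Div'_d$ is finite. As $\Div_d$ is defined by $d$ equations, it is flat.

In characteristic zero the periodic points are $0$ and the roots of the $E_l$. The condition $D\mid\partial D$ excludes $0$, since $\partial$ lowers a positive order of vanishing there by one. A tangent vector at $D$ gives a $\gamma$-invariant element of $(D^{-1}A/A)[1/p]$. This is zero because $\kappa^{-jp^l}\ne1$ for $j>0$.
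\end{proof}

\subsection{Witt vectors}
Let ${\bf W}=\Z_p[x_0,x_1,\ldots]$ be the coordinate ring of the Witt vectors, graded by $\deg x_l=p^l$, and let $w_l=\sum_{i\le l}p^ix_i^{p^{l-i}}$ be the ghost components. For $D=\prod E_l^{j_l}$ put $w^D=\prod w_l^{j_l}$. These monomials form a basis of ${\bf W}[1/p]$.

\begin{prop}\label{prop:witt}
If $\Phi=\sum_Dc(D)w^D\in{\bf W}$ is homogeneous of degree $d$, then $\sum_Dc(D)b(D)\in\Z_p$ for every function $b$ on $\Div_d$.
\end{prop}
\begin{proof}
Let $g=\sum a_jv^j$ be a polynomial with indeterminate coefficients, and let $\phi$ be the Frobenius lift $a_j\mapsto a_j^p$ on $\Z_p[a]$. Let ${\rm N}$ be Coleman's norm operator \cite{Col}, given by $({\rm N}g)(v)=\prod_{\varphi(\alpha)=v}g(\alpha)$. Since $\varphi(v)\equiv v^p\bmod p$, we have ${\rm N}g\equiv g^\phi\bmod p$, and the trace for $\varphi$ is divisible by $p$. The latter shows that $g\equiv g'\bmod p^j$ implies ${\rm N}g\equiv{\rm N}g'\bmod p^{j+1}$ for $j\ge1$. Hence ${\rm N}^lg\equiv({\rm N}^{l-1}g)^\phi\bmod p^l$.

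By Dwork's lemma, the elements
$$({\rm N}^lg)(-p)=\prod_{E_l(\alpha)=0}g(\alpha)$$
are the ghost components of a Witt vector over $\Z_p[a]$. Evaluating $\Phi$ on this vector gives
$$\sum_Dc(D)\prod_{D(\alpha)=0}g(\alpha)\in\Z_p[a].$$
The coefficients of $\prod g(\alpha)$ are the monomial symmetric functions in the roots of $D$. As the degree of $g$ grows, they span the functions on $\Div_d$.
\end{proof}

For example, $x_1=(w_1-w_0^p)/p$ expresses the congruence $E_1\equiv E^p\bmod p$.

Write $z_\tau$ for the function $\tau:\CO_K\to\CO$. Let $\xi_{\tau,0},\xi_{\tau,1},\ldots\in F[z_\sigma:\sigma\in S]$ be the coordinates of the Witt vector whose $l$-th ghost component is $z_{\tau\varphi^{l+1}}$.

\begin{lem}\label{lem:int}
The $\xi_{\tau,l}$, applied to the $n$ coordinates, generate the $\CO$-algebra of $\CO$-valued polynomial functions on $\CO_K^n$.
\end{lem}
\begin{proof}
They are $\CO$-valued by Dwork's lemma. By induction, the top homogeneous part of $\xi_{\tau,l}$ is a unit times $z_{\tau\varphi}^{p^l}/(p^l)!$. Indeed, the valuation of the top part of $p^{i-l}\xi_{\tau,i}^{p^{l-i}}$ exceeds that of $1/(p^l)!$ by $(p^{l-i}-1)/(p-1)-(l-i)$, which is zero for $i=l-1$ and positive for smaller $i$.

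So the top parts of the monomials in the $\xi_{\tau,l}$ span the divided power algebra on $\Hom_{\Z_p}(\CO_K^n,\CO)$. By Mahler's basis, the top part of any $\CO$-valued polynomial lies in that algebra. Now use induction on the degree.
\end{proof}

\section{The space of torsion modules}

\subsection{Local structure}
A $\nabla$-module which is free of rank $d$ over its coefficient ring is a pair of matrices $X,Y$, giving $v$ and $\nabla$, with
\begin{equation}\label{eq:XY}
YX=\gamma(v)(X)\,Y+\partial v(X).
\end{equation}
We impose this equation in the regular scheme
$$\Spec\big(\Z_p[[s]]\otimes_{\Z_p[s]}\Z_p[X,Y,\det(1+XY)^{-1}]\big),$$
where the $s_i$ are the coefficients of the characteristic polynomial of $X$. Let $\CM_d$ be the quotient of the resulting scheme by $\gl_d$. Its tangent complex at $Q$ is $\RHom(Q,Q)[1]$. The matrix $1+XY$ is automatically invertible when $p$ and $X$ are nilpotent.

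This stack resembles the stack of tame Langlands parameters \cite{DHKM}, and part (2) below is modelled on Shotton's description of generic deformation rings for $\ell\ne p$ \cite{Sho}.

\begin{prop}\label{prop:M}
\begin{enumerate}
\item $\CM_d$ is of finite type over $\Z_p$. Along its special fibre it is a flat local complete intersection of relative dimension $0$.
\item For each generic point of the special fibre there are a partition $(\lambda_i)$ of $d$ and a smooth chart $U\to\CM_d$ at that point, such that $U$ is smooth over $\prod_i\Div_{\lambda_i}$ and the universal module on $U$ is $\bigoplus_i\CO_U[v]/D_i$.
\end{enumerate}
\end{prop}
\begin{proof}
By (\ref{eq:XY}), $1+XY$ conjugates $X$ to $\gamma(v)(X)$. So the characteristic polynomial lies in the finite scheme $\Div'_d$. It follows that $\CM_d$ is of finite type, and that $X$ is nilpotent on the special fibre. For a given $X$, the possible $Y$ form an affine space of the same dimension as the centralizer of $X$. Thus each Jordan type $\lambda$ contributes an irreducible stratum of dimension $d^2$. Since there are $2d^2$ variables and $d^2$ equations, (1) follows.

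A module with a cyclic vector is $C[v]/D$ together with $a=\nabla(1)$, where $1+va$ is a unit. The only condition is $\gamma(D)a+\partial D\equiv0\bmod D$. As $\gamma D=D+v\partial D$, this says that $D\mid\partial D$. So such modules of rank $j$ are classified by an open subset $U_j$ of an affine space over $\Div_j$, and $U_j$ is smooth over $\CM_j$.

The direct sum map $\prod_i U_{\lambda_i}\to\CM_d$ is smooth wherever $\RHom$ vanishes between distinct summands. In characteristic $p$, linearizing (\ref{eq:XY}) shows that $\RHom$ vanishes between two one-dimensional modules unless their values of $\nabla$ differ by an element of $\F_p$. The composition factors of the $i$-th summand have $\nabla\in a_i(0)+\F_p$. The map is therefore smooth when the $a_i(0)$ are distinct modulo $\F_p$. The image of its smooth locus is open and meets the stratum $\lambda$, so it contains the generic point of that stratum.
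\end{proof}

We shrink $\CM_d$ to its complete intersection locus and discard any component which misses the special fibre. Every component of the generic fibre then meets one of the charts $U$. By Lemma~\ref{lem:div}, $\CM_d$ is generically reduced, hence reduced. Moreover every module in the generic fibre is supported on the roots of the $E_l$.

\subsection{Cycles}\label{sec:cycles}
Fix $\vec d=(d_\tau)_{\tau\in S}$, and let $\CM=\prod_\tau\CM_{d_\tau}$ over $\CO$. Take variables $w_{\tau,l,i}$ for $1\le i\le m$, where $m\ge n$ and $m\ge d_\tau$ for all $\tau$. Give $w_{\tau,l,i}$ degree $p^l$ in the component $\tau$. Let ${\bf S}$ be the space of polynomials over $F$ of degree $\vec d$ which are symmetric in $i$ for each pair $(\tau,l)$ separately. We call $\Phi\in{\bf S}$ \emph{integral} if it has coefficients in $\CO$ when written in the Witt coordinates of the vectors with ghost components $(w_{\tau,l,i})_l$.

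At a generic point of $\CM_F$, the module $Q_\tau$ has elementary divisors $E_l^{j(\tau,l,i)}$ for some exponents $j(\tau,l,i)$. For $\Phi\in{\bf S}$, let $c_\Phi$ be the cycle on $\CM_F$ in which that component appears with the coefficient of $\prod w_{\tau,l,i}^{j(\tau,l,i)}$ in $\Phi$.

The space ${\bf S}$ is spanned by products of complete symmetric polynomials $H_j(w_{\tau,l,1},\ldots,w_{\tau,l,m})$. Given such a product $\Phi$, order its factors by increasing $l$. Let $\widetilde\CM\to\CM_F$ be the proper derived stack of flags of $\nabla$-submodules in the $Q_\tau$ having, for each factor, a graded piece of dimension $jp^l$ supported on $E_l$. It is open in the stack obtained by imposing (\ref{eq:XY}) on a parabolic subalgebra $\mathfrak p$ and dividing by the parabolic group. So it is quasi-smooth, and its tangent complex $\mathfrak p\to\mathfrak p^2\to\mathfrak p$ has class zero in $K$-theory.

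\begin{lem}\label{lem:flags}
The derived direct image of $\CO_{\widetilde\CM}$ has cycle $c_\Phi$.
\end{lem}
\begin{proof}
Consider a geometric generic point of a chart $U$. The composition factors of $Q_\tau$ are copies of $A/E_l$. For the $i$-th summand, $\gamma^{p^l}$ acts on them by the scalars $\kappa^{jp^l}\prod_{E_l(\alpha)=0}(1+\alpha a_i(\alpha))$, with $j=0,1,\ldots$. As the $a_i$ are generic, the factors are pairwise non-isomorphic. So a submodule is a direct sum of submodules of the summands, and it has no non-zero map to the quotient.

The fibre of $\widetilde\CM$ is therefore finite and reduced. It is classical, since it has the expected dimension. Its points are the ways of distributing the exponents $j(\tau,l,i)$ among the graded pieces, and their number is the coefficient defining $c_\Phi$.
\end{proof}

\section{Integrality of traces}

\subsection{Integral cycles}
Let $P$ be a reduced scheme over $\CO$ which is a flat local complete intersection of relative dimension $s$, with dualizing line bundle $\omega_P$. If $\pi:P'\to P_F$ is proper and $P'$ is smooth of dimension $s$, we obtain a map
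\begin{equation}\label{eq:fund}
\Omega^s_{P_F}\to\pi_*\Omega^s_{P'}\to\omega_{P_F}.
\end{equation}
It is determined by its values at the generic points, where it is multiplication by the coefficients of the cycle $\pi_*[P']$. By resolution of singularities and linearity, every $s$-cycle $c$ on $P_F$ with coefficients in $F$ thus defines a map $\theta_c:\Omega^s_{P/\CO}\to\omega_P[1/p]$. This is its fundamental class in the sense of El Zein and Ang\'eniol \cite{Ang}.

\begin{defn}
The cycle $c$ is \emph{integral} if $\theta_c$ takes values in $\omega_P$.
\end{defn}

The coefficients of an integral cycle can have large denominators. The condition is local for the smooth topology. As $P$ is Cohen-Macaulay, it can be checked at the generic points of the special fibre.

\begin{prop}\label{prop:integral}
If $\Phi\in{\bf S}$ is integral, then the pullback of $c_\Phi$ to any scheme smooth over $\CM$ is integral.
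\end{prop}
\begin{proof}
By Proposition~\ref{prop:M}, we may check this on an affine space over $\Spec B$, where $\Spec B=\prod_{\tau,i}\Div_{\lambda_{\tau,i}}$. The dualizing module of $B$ is $\Hom_\CO(B,\CO)$, and $\Omega_{B/\CO}$ is torsion. So the condition is that $\sum_Dc(D)b(D)\in\CO$ for all $b\in B$. Here $D=(D_{\tau,i})$, and $\sum c(D)w^D$ is the part of $\Phi$ of degree $\lambda_{\tau,i}$ in the Witt vector indexed by $(\tau,i)$. That part lies in a tensor product of graded pieces of $\CO\otimes{\bf W}$, and we apply Proposition~\ref{prop:witt} to each factor.
\end{proof}

\subsection{A trace formula}
Suppose that $P$ is separated, that $W$ is a proper derived $\CO$-scheme, and that $i:W\to P$ is a quasi-smooth closed immersion of codimension $s$. The dualizing complex of $W$ is the line bundle $\omega_W=i^*\omega_P\otimes\det\mathcal N$, with trace map $\int_W:H^0(W,\omega_W)\to\CO$. The conormal map $\mathcal N^\vee\to i^*L_{P/\CO}$ and the class $\theta_c$ give
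$$\det\mathcal N^\vee\to i^*\textstyle\bigwedge^sL_{P/\CO}\to i^*\Omega^s_{P/\CO}\to i^*\omega_P[1/p],$$
that is, a section $J_c$ of $\omega_W[1/p]$. If $c$ is integral, then $J_c$ comes from $H^0(W,\omega_W)$.

For finite complete intersections, the next lemma is Tate's formula \cite[Appendix]{MR}.

\begin{lem}\label{lem:tate}
Let $P'$ be smooth and separated of dimension $s$ over $F$, and let $W'\subset P'$ be proper and quasi-smooth of codimension $s$. Let $J\in H^0(W',\omega_{W'})$ be the determinant of the conormal map. Then for $h\in H^0(W',\CO_{W'})$,
$$\tr\big(h\mid R\Gamma(W',\CO_{W'})\big)=\int_{W'}hJ.$$
\end{lem}
\begin{proof}
Let $X\to B$ be separated and quasi-smooth of virtual dimension zero, with a section $\sigma$. The composite
$$\sigma_*\CO_B=\sigma_*\sigma^!\omega_{X/B}\to\omega_{X/B}\to\sigma_*\sigma^*\omega_{X/B}$$
gives a section $\delta(\sigma)$ of $\sigma^*\omega_{X/B}$, compatible with base change in $B$. Take $B=W'$, $X=W'\times W'$ and $\sigma$ the diagonal. By duality, $R\Gamma(X,\omega_{X/B})$ is the endomorphism complex of $R\Gamma(W',\CO_{W'})$. The first arrow sends $h$ to multiplication by $h$, and the trace is restriction to the diagonal followed by $\int_{W'}$. So the trace of $h$ is $\int_{W'}h\delta(\sigma)$, and it remains to show that $\delta(\sigma)=J$.

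Deform $X\subset Y=B\times P'$ to the normal space along $\sigma$. Thus a point of $\widetilde X$ over $T\to B\times\A^1$ is a $B$-map $T\to X$, identified with $\sigma$ on the derived fibre of $T$ over $0$, and $\widetilde Y$ is defined in the same way. In local coordinates $x$ centred at $\sigma$, if $X$ is given by equations $g(x)$, then $\widetilde X$ is given by $g(\epsilon x)/\epsilon$. Hence $\widetilde X\subset\widetilde Y$ is quasi-smooth of codimension $s$. Its fibre at $\epsilon=1$ is $X$, and its fibre at $\epsilon=0$ is the derived kernel of the linear map $dg:T_{P'}|_B\to\mathcal N$.

The family is $\G_m$-equivariant. Along the section, the tangent bundle of $\widetilde Y$ and the normal bundle of $\widetilde X$ are the pullbacks of $T_{P'}|_B$ and $\mathcal N$, with the same weight. So the dualizing bundle is constant of weight zero there, and its invariant section $\delta$ is independent of $\epsilon$.

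We are reduced to the kernel of a map of rank $s$ bundles, and by base change to the universal such map. Its base is smooth, and $\delta$ is the determinant on the dense open set where the map is invertible. Hence it is the determinant everywhere.
\end{proof}

\begin{prop}\label{prop:trace}
Let $h\in H^0(W,\CO_W)$, and put $I(c)=\int_WhJ_c$. If $c$ is integral, then $I(c)\in\CO$. If $\mathcal E$ is a bounded coherent complex on $P_F$ with $s$-cycle $c$, then
$$I(c)=\tr\big(h\mid R\Gamma(W_F,i^*\mathcal E)\big).$$
\end{prop}
\begin{proof}
The first assertion follows from the construction of $J_c$. Both sides of the second are additive in $\mathcal E$. The Grothendieck group of $P_F$ is generated by the $R\pi_*\CO_{P'}$ with $\pi$ as in (\ref{eq:fund}): resolve an integral subscheme, and multiply it by a projective space to reach dimension $s$. For such an $\mathcal E$, put $W'=W\times_PP'$. By (\ref{eq:fund}) and base change, $J_c$ is the direct image of the section $J$ of $\omega_{W'}$. Now apply Lemma~\ref{lem:tate}.
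\end{proof}

\section{The space of bounded lattices}

\subsection{The lowest regular weight}
Let $\CC$ be the stack of $\nabla$-modules $M$ which are projective of rank $n$ over $\CO_K\otimes C[[v]]$. We define $\CF\to\CC$ to classify chains of $\nabla$-modules
$$\varphi^*M=N_0\supset N_1\supset\cdots\supset N_{n-1}=N$$
such that, in each component $\tau$, the quotient $G_i=N_i/N_{i+1}$ is killed by $E$, is locally free of rank $n-1-i$, and has $\nabla=b_i$.

The derived structure is defined inductively, starting from $N_{-1}=E^{-1}N_0$. The operator $\nabla-b_i$ on $N_i/EN_i$ kills the subbundle $G_{i-1}(1)$. It therefore induces a map $N_i/EN_{i-1}\to N_i/EN_i$, whose source has rank $i$. In the Grassmannian of quotients $N_i/EN_i\to G_i$, we take the derived zero locus of the composite. This step has virtual dimension
$$(i+1)(n-1-i)-i(n-1-i)=n-1-i.$$
So $\CF\to\CC$ is projective and quasi-smooth of virtual dimension $fn(n-1)/2$.

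After inverting $p$ the $b_i$ are distinct, and each step amounts to choosing a corank one quotient of $G_{i-1}$. The tower then becomes the product over $\tau$ of the flag varieties of $(\varphi^*M/E)_\tau$, and $N$ has relative position $\eta=(n-1,\ldots,0)$ in $\varphi^*M$.

\subsection{Bounded lattices}
\begin{defn}
A \emph{bounded lattice} of degree $\vec d$ is a point $(M,N_\bullet)$ of $\CF$ together with an exact sequence of $\nabla$-modules
$$0\to M\to N\to Q\to0,\qquad Q\in\CM.$$
\end{defn}

Let $\CW$ be the derived stack of bounded lattices, over rings in which $p$ is nilpotent. The inclusion $M\subset\varphi^*M$ makes $M[1/v]$ an \'etale module. So we have a correspondence
$$\CX\longleftarrow\CW\longrightarrow\CM.$$

\begin{lem}\label{lem:tangent}
The tangent complex $T_{\CW/\CM}$ is perfect of amplitude at most $1$, and has the same class in $K$-theory as $T_{\CF/\CC}$.
\end{lem}
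\begin{proof}
Let $\CG$ classify a point of $\CF$ together with a surjection $N\to Q$. It has two maps $\alpha,\beta$ to $\CC$, given by $M$ and by $\ker(N\to Q)$, and $\CW$ is their equalizer. So $T_{\CW/\CM}$ is the fibre of
$$d\alpha-d\beta:T_{\CG/\CM}\to T_\CC=\RHom(M,M)[1].$$
The complex $T_{\CG/\CM}$ is a successive extension of $T_\CC$, $T_{\CF/\CC}$ and $\RHom(N,Q)$. The first of these lies in degrees $-1,0$, and the others lie in degrees $0,1$. This gives the amplitude. Also $\RHom(N,Q)$ is perfect of class zero, since $\gamma^*N\cong N$.

As $p$ is nilpotent and $\varphi(E)\equiv E^p\bmod p$, we have $\varphi(E)^j\varphi^*M\subset E^{j+1}M$ for all large $j$. A first-order deformation of $M$ trivialized modulo $E^j$ gives one of $\varphi^*M$ trivialized modulo $\varphi(E)^j$. The chain and the quotient $Q$ extend to it as constant data. This defines a map
$$\iota:T_j=\RHom(M,E^jM)[1]\to T_{\CG/\CM}$$
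such that $d\alpha\circ\iota$ is the inclusion. The map $d\beta\circ\iota$ is Frobenius pullback followed by restriction to $M$. On the defining two-term complexes it sends $T_{j'}$ into $T_{j'+1}$ for all $j'\ge j$. Hence $(d\alpha-d\beta)\iota$ is an automorphism of $T_j$ followed by the inclusion.

It follows that $T_{\CW/\CM}$ is the fibre of a map ${\rm cone}(\iota)\to T_\CC/T_j$. Both complexes are perfect, and their classes differ by that of $T_{\CF/\CC}$.
\end{proof}

Fix an $\CO$-algebra homomorphism $y:\Lambda\to\CO$.

\begin{prop}\label{prop:W}
The derived fibre product $\CW\times_\CX\Spf R\times_{\Spf\Lambda,y}\Spf\CO$ is the $p$-adic completion of a projective derived $\CO$-scheme $W$. It has a map $R\to H^0(W,\CO_W)$, and:
\begin{enumerate}
\item the map $W\to\CM$ factors through a separated scheme $P$, smooth over $\CM$ of some relative dimension $s$, in which $W$ is closed and quasi-smooth of codimension $s$;
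\item $T_{W/\CM}$ and $T_{\CF/\CC}$ have the same $\ell$-adic Chern classes on $W$, for $\ell\ne p$.
\end{enumerate}
\end{prop}
\begin{proof}
Over rings killed by $p^a$, a fixed power of $v$ kills $\varphi^*M/M$, because $\CM$ is of finite type. So over an Artinian quotient of $R$, the lattices $M$ lie in a bounded part of the affine Grassmannian, as in \cite[\S1]{Kis08} (see also \cite{BV}). The remaining data are closed conditions in Quot schemes. The classical truncation of $\CW\times_\CX\Spf R$ is therefore projective over $\Spf R$, with an ample bundle built from the determinants of the lattices.

In characteristic $p$, the lattice $v^jM$ is $\varphi$-stable of bounded height for a fixed large $j$. By (d), the ideal defining $R_\red$ is nilpotent on the special fibre. So after imposing $y$, the formal scheme is $p$-adic and projective over $\CO$. By Lemmas~\ref{lem:smooth} and~\ref{lem:tangent} and facts (i) and (ii), the derived fibre product is representable, and it algebraizes together with the bundles and maps defining $Q$ and $N_\bullet$. The map $W\to\CM$ is quasi-smooth of virtual dimension
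$$fn(n-1)/2+n^2-r=0.$$

Choose a closed immersion of $W$ in a projective space, and surjections $\CO(-j)^a\to Q_\tau$ on $W$. Let $P$ classify a point of that projective space, a point of $\CM$, and such surjections. This is a scheme, quasi-affine over a product of Grassmann bundles and smooth over $\CM$, which proves (1).

On the reduced special fibre, the tangent complex of $\Spf R$ over $\CX$ is pulled back from $\Spec\F$, so it is trivial. Thus (2) holds there by Lemma~\ref{lem:tangent}, and on $W$ by proper base change.
\end{proof}

\section{Bounded lattices and crystalline lifts}

\subsection{The generic fibre}
Consider the finitely many types $\mu$ with entries in $[0,n+\sum d_\tau]$. Call $y$ \emph{general} if each of these $R^\mu[1/p]$ is \'etale over $\Lambda$ above $y$, with empty fibre when $\mu$ is not regular. By (b), this excludes only a proper closed subset of $\Spec\Lambda[1/p]$. Assume that $y$ is general, and enlarge $F$ so that the points $x$ of these fibres are rational. Then
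\begin{equation}\label{eq:sum}
\Tr_\mu(h)(y)=\sum_{x\ {\rm of\ type}\ \mu}h(x).
\end{equation}

Let $\Phi$ be a product of complete symmetric polynomials as in \S\ref{sec:cycles}, and put $\widetilde W=W_F\times_{\CM_F}\widetilde\CM$. We compare $\widetilde W$ with a space of graded lattices. Given $n$-dimensional spaces $V_\sigma$ for $\sigma\in S$, let $\Fl$ be the product of their flag varieties. We view $\Fl$ as the space of graded sublattices of type $\eta$ in the $V_\sigma[t]$. Let $Z$ classify chains of graded lattices
\begin{equation}\label{eq:chain}
V_\sigma[t]\supset L_\sigma^0\supset L_\sigma^1\supset\cdots\supset L_\sigma^{\rm last},\qquad L^0\in\Fl,
\end{equation}
having one step of colength $j$ for each factor $H_j(w_{\tau,l,\bullet})$ of $\Phi$ with $\tau\varphi^{l+1}=\sigma$, in the given order.

The scheme $Z$ is the $\G_m$-fixed locus in a tower of Quot schemes of the affine line. So it is smooth and projective. The last lattice defines a filtration on $V$. This gives a map from $Z$ to a union of partial flag varieties. Both this map and $Z\to\Fl$ are equivariant for $\prod\gl(V_\sigma)$, hence smooth. For a point $x$ as above, with representation $\rho_x$, take $V=\D_{\rm cris}(\rho_x)$ and let $Z_x$ be the fibre over the Hodge filtration.

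\begin{lem}\label{lem:fibre}
The classical truncation of $\widetilde W$ is $\coprod_xZ_x$. The ring $R$ acts on $Z_x$ through $x$, and $T_{\CF/\CC}$ pulls back to $T_\Fl$.
\end{lem}
\begin{proof}
Let $B$ be a finite local $F$-algebra. By properness, a $B$-point of $W$ comes from a bounded lattice $M$ over a finite $\CO$-subalgebra $B^\circ$. Extend scalars to the ring $\CR^+$ of analytic functions on the open $\pi$-disc over $B$, and put $V=(M/vM)\otimes_{B^\circ}B$.

As for ordinary Wach modules \cite[\S II.2]{Ber04}, there is a unique $\Gamma$-equivariant formal lifting of $V$ at $\pi=0$. By uniqueness it commutes with $\varphi$. The Frobenius equation makes it converge near $0$ and continues it to the whole disc. Since $\varphi^*M/M$ is supported on the $E_l$, we obtain
$$M\otimes\CR^+[\pi/t]=V\otimes\CR^+[\pi/t].$$
By \cite[Thm.~3.6]{Ber02}, the representation over $B$ is crystalline, with $\D_{\rm cris}=V$.

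The completion of $M_\tau$ at $E_l$ is a $\Gamma$-stable lattice in $V_\tau\otimes\Q_p(\mu_{p^{l+1}})((t))$. It therefore descends to a graded lattice. We transport it by $\varphi^{-l-1}$ to a lattice $M_{\tau,l}$ in $V_\sigma[t^{\pm1}]$, where $\sigma=\tau\varphi^{l+1}$. The same procedure applied to $(\varphi^*M)_\tau$ gives $V_\sigma[t]$ if $l=0$, and $M_{\tau\varphi,l-1}$ if $l>0$. So the inclusions $M\subset N\subset\varphi^*M$ join up to give a descending chain in each $V_\sigma[t]$. A flag on $Q$ refines it to a chain (\ref{eq:chain}); a piece of dimension $jp^l$ supported on $E_l$ descends to one of length $j$. For large $l$, the lattice $M_{\tau,l}$ is the one attached to the Hodge filtration \cite[\S5]{Ber02}.

In particular the Hodge type is one of the $\mu$ above. By (b) and the choice of $y$, the map $R\to B$ factors through some $x$. The construction applies equally over affinoids, so by GAGA it defines a morphism to $\coprod Z_x$. It remains to see that this morphism is bijective on $B$-points.

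The chain determines $M\otimes\CR^+$ inside $V\otimes\CR^+[1/t]$. Intersecting with the overconvergent $(\varphi,\Gamma)$-module recovers $M[1/p]$. Conversely, suppose a chain is given. The Wach module of $\rho_x\otimes B$ has the Hodge lattice at every $E_l$. Enlarge it at finitely many $E_l$ as the chain prescribes. The result is a free module $M_B$ with $M_B\subset N_B\subset\varphi^*M_B$ and the required flag.

Finally $M_B$ has an integral model, unique up to enlarging $B^\circ$. If $B$ is a field, the model is the intersection of $M_B$ with the integral $(\varphi,\Gamma)$-module of $\rho_x$. This is free and spans that module \cite[Lemme~II.1.3]{Ber04}; it is $\nabla$-stable and contained in its Frobenius pullback. In general, lift a basis from the residue field of $B$. The matrices of $\nabla$, of the inclusion in $\varphi^*M$, and of the changes of basis have bounded denominators and are integral modulo nilpotents. So they are defined over some $B^\circ$. Then $\varphi^*M/M$ is finite free over $B^\circ$, and $N_\bullet$ extends by properness after enlarging $B^\circ$ again.
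\end{proof}

For $\Phi\in{\bf S}$, let $\Phi^\flat$ be the symmetric polynomial obtained by substituting
$$w_{\tau,l,i}\mapsto z_{\tau\varphi^{l+1},i}\quad(i\le n),\qquad w_{\tau,l,i}\mapsto0\quad(i>n).$$
Fix $h\in R$. Let $\Theta$ be the linear form on symmetric Laurent polynomials defined by $\Theta(\chi_\mu)=\Tr_\mu(h)$.

\begin{prop}\label{prop:formula}
If $y$ is general, then $I(c_\Phi)=\Theta(\Phi^\flat)(y)$ for all $\Phi\in{\bf S}$.
\end{prop}
\begin{proof}
By linearity we may assume that $\Phi$ is a product of complete symmetric polynomials. Let $\widetilde W_x$ be the part of $\widetilde W$ over $x$. By Lemma~\ref{lem:flags}, Proposition~\ref{prop:trace} and base change,
$$I(c_\Phi)=\tr\big(h\mid R\Gamma(\widetilde W,\CO_{\widetilde W})\big)=\sum_xh(x)\,\chi(\widetilde W_x,\CO_{\widetilde W_x}),$$
since $h-h(x)$ is nilpotent on $\widetilde W_x$.

Now $\widetilde W_x$ is quasi-smooth of virtual dimension zero, with smooth truncation $Z_x$. Its homotopy sheaves are the exterior powers of ${\rm Ob}^\vee$, where the obstruction bundle ${\rm Ob}$ has rank $\dim Z_x$ on each component. By Riemann-Roch, its Euler characteristic is $\int_{Z_x}c_{\rm top}({\rm Ob})$.

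By Proposition~\ref{prop:W}(2), and since the tangent complex of $\widetilde\CM$ has class zero, ${\rm Ob}$ has the Chern classes of $T_{Z_x}-T_\Fl$. As $Z_x$ has trivial normal bundle in $Z$, these are the Chern classes of $T_{Z/\Fl}$. This bundle also has rank $\dim Z_x$, because the type $\mu$ of $x$ is regular.

We apply Bott's residue formula for a maximal torus fixing the Hodge flag. The fixed points of $Z_x$ are the chains of monomial lattices ending in $t^\mu$. Consider one with $L^0=t^{w\eta}$, where $w\in S_n^S$. Its contribution is the ratio of the equivariant Euler classes of $T_{Z/\Fl}$ and $T_{Z_x}$. This is the ratio of the Euler classes of the flag variety at the Hodge flag and at $L^0$, which is ${\rm sgn}(w)$.

So the Euler characteristic is the coefficient of $z^\mu$ in $\Phi^\flat\sum_w{\rm sgn}(w)z^{w\eta}$, that is, the coefficient of $\chi_\mu$ in $\Phi^\flat$. The proposition now follows from (\ref{eq:sum}).
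\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The regular $\chi_\mu$ form a basis of the Laurent polynomial functions on $\mathfrak c$, and these are dense in the continuous functions. So the two assertions are equivalent, and we must show that $\Theta(\psi)\in\Lambda$ whenever $\psi$ is $\CO$-valued on $\mathfrak c$.

Suppose that $\Phi\in{\bf S}$ is integral. Propositions~\ref{prop:integral}, \ref{prop:trace} and~\ref{prop:formula} show that $\Theta(\Phi^\flat)\in\Lambda[1/p]$ has integral values at all general points over all finite extensions of $F$. These points are dense in the open polydisc, so $\Theta(\Phi^\flat)\in\Lambda$.

Let $a_{\tau,i}$ be the Witt vector with ghost components $(w_{\tau,l,i})_l$, and let $e_j$ be the $j$-th elementary symmetric polynomial. The Witt vector $e_j(a_{\tau,1},\ldots,a_{\tau,m})$ has ghost components $e_j(w_{\tau,l,\bullet})$. Its coordinates are therefore homogeneous, symmetric for each $l$ separately, and integral. The substitution $\flat$ takes its $l$-th coordinate to $\xi_{\tau,l}$ applied to the $j$-th elementary symmetric function of the eigenvalues.

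Any monomial in these coordinates is an integral element of ${\bf S}$, for suitable $\vec d$ and $m$. By Lemma~\ref{lem:int}, it follows that $\Theta(\psi)\in\Lambda$ for every $\CO$-valued polynomial $\psi$ on the space $\CO_K^n$ of all monic polynomials of degree $n$.

Now let $\psi$ be $\CO$-valued only on $\mathfrak c$, and put $\nu=\prod_{\tau,i}z_{\tau,i}$. For large $j$, the function $\nu^j\psi$ is an $\CO$-valued polynomial on $\CO_K^n$. Twisting by the $j$-th power of the cyclotomic character identifies the rings $R$ and $R_\red$ of $\bar\rho$ with those of its twist, and adds $j$ to every Hodge-Tate weight. Applying the previous paragraph to the twist and to $\nu^j\psi$ gives $\Theta(\psi)\in\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cong}]
(1) Let $g\in\mathfrak c$, viewed as a monic polynomial in $X$. The $\tau$-factor of $\chi_\mu(g)$ is the determinant of $X^{\mu_{\tau,1}},\ldots,X^{\mu_{\tau,n}}$ in $\CO[X]/\tau(g)$, with respect to the basis $X^{n-1},\ldots,1$. The companion matrix of $g$ lies in $\gl_n(\CO_K)$, so $X^{ep^m}\equiv1\bmod p^{m+1}$ in this ring. Hence $\chi_\mu\equiv\chi_{\mu'}\bmod p^{m+1}$ on $\mathfrak c$, and Theorem~\ref{thm:main} applies.

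(2) The trace form gives a map $\theta:R^\mu\to\Hom_\Lambda(R^\mu,\Lambda)$. It is injective because $R^\mu$ is reduced and torsion-free. Let $p^c$ kill the $p$-power torsion in its cokernel. If $h\in R$ vanishes in $R^{\mu'}$, then $\Tr_\mu(hR)\subset p^{m+1}\Lambda$ by (1). So $\theta(h)=p^{m+1}\zeta$ for some $\zeta$, and $p^c\zeta=\theta(h')$ for some $h'$. Thus $h=p^{m+1-c}h'$ in $R^\mu$.

Suppose that $R^\mu/\varpi$ is reduced. By (c) it is then a quotient of $R_\red$, equidimensional of dimension $r$. By the Cohen-Gabber theorem \cite{KS}, we can choose the $y_i$ so that $R_\red$ is generically \'etale over $\Lambda/\varpi$. Then $R^\mu/\varpi$ is torsion-free and generically \'etale over $\Lambda/\varpi$, so $\theta$ is injective modulo $\varpi$. Its cokernel has no $p$-torsion, and we can take $c=0$.
\end{proof}

\begin{rem}
The coefficients of the characteristic polynomial of $\varphi^{-f}$ on $M_\tau/vM_\tau$ are also functions on $W$. On $Z_x$ they give the characteristic polynomial of $\varphi^{-f}$ on $\D_{\rm cris}(\rho_x)$. The same proof therefore applies when $h$ is a polynomial over $R$ in these coefficients, which play the role of Hecke operators at $p$. Omitting the final twist, one obtains a measure on $\CO_K^n$ which interpolates the traces of $h$ over all regular $\mu$ with non-negative entries.
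\end{rem}

\end{document}
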